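\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Inverse Inequalities for RBF Networks and the Surface Law for Coulomb and Riesz Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of particles that a Coulomb gas places in a large ball has long been expected to have a variance no larger than a multiple of the surface area. We prove this surface law at every temperature for the three-dimensional gas with periodic boundary conditions, and, on average over the center of the ball, for the gas in a quadratic trap. For the periodic Riesz gas with interaction $\abs{x}^{-s}$ in dimension $d\geq2$, we obtain the surface law for $0\leq s\leq (d-1)/2$ and hyperuniformity for $0\leq s\leq d/2$. For all $0<s<d$, we show that every infinite-volume limit has a well-defined potential, satisfies the grand canonical Gibbs equations, and is not number rigid. The proofs treat the potential as a radial basis function (RBF) network and rest on stability and Bernstein inequalities for it.
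\end{abstract}

\section{Introduction}
Two basic questions arise for a system of particles with long-range repulsion. One is how much the number of particles in a ball of radius $R$ fluctuates. The other is how to describe the infinite system, whose potential is given by a divergent sum. For independent points in $\R^d$, the variance of the number of particles has order $R^d$. A system is called hyperuniform if the variance is $o(R^d)$, \cite{r:torquato}, and it obeys the surface law if the variance is $O(R^{d-1})$. By a theorem of Beck, a stationary point process of positive intensity cannot have variance $o(R^{d-1})$, \cite{r:beck}. We will approach both questions through an inverse theorem of the kind used in RBF approximation.

The surface law for Coulomb systems goes back to 1980, when Martin and Yalcin derived it from assumptions on the decay of correlations, \cite{r:martin}; see also \cite{r:jancovici}. Lebowitz and Martin studied the fluctuations of the potential under similar assumptions, \cite{r:lebowitz}. Such decay is not expected in a crystalline phase. In 2019, Chatterjee proved the law up to a logarithm for a hierarchical model of the three-dimensional gas, and pointed out that the problem was open for the gas itself, \cite{r:chatterjee}. In 2021, Armstrong and Serfaty obtained local laws for Coulomb gases down to the microscopic scale, \cite{r:armstrong}, and Lebl\'e proved that the confined planar gas is hyperuniform, \cite{r:leble1}. For confined Coulomb gases, smooth linear statistics at scale $R$ are known to fluctuate by $O(R^{d-2})$, \cite{r:bauerschmidt,r:leble2,r:serfaty}. Peilen and Serfaty proved local laws and fluctuation bounds for the Riesz interactions $\abs{x}^{-s}$ with $d-2<s<d$, \cite{r:peilen}, and Boursier found the sharp fluctuations for $d=1$, \cite{r:boursier}.

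Less is known about the second question, which is a central open problem in Lewin's survey \cite{r:lewin}. For $d-1<s<d$, Dereudre and Vasseur constructed a limit of the periodic gas that satisfies the Dobrushin--Lanford--Ruelle (DLR) equations, \cite{r:dereudre}. They also showed that this limit is not number rigid, which means that the particles outside a bounded set do not determine the number inside. Thoma proved non-rigidity for the Coulomb gas in dimension $d\geq3$, \cite{r:thoma1}.

We will work mainly with $N$ particles on a torus of volume $N$ and dimension $d\geq2$, at an arbitrary positive temperature. The exponent satisfies $0\leq s<d$, where $s=0$ stands for the logarithmic interaction. If $\mu(B_R)$ is the number of particles in a ball of radius $R\geq1$, Theorem \ref{thm:var} states that
\begin{equation}\label{eq:main}
 \Var\mu(B_R)\leq CR^{\max\{d-1,\,2s\}},
\end{equation}
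with $C$ independent of $N$. When $2s>d-1$, the bound improves to $o(R^{2s})$ in every infinite-volume limit. Thus the surface law holds for $s\leq(d-1)/2$, which includes the three-dimensional Coulomb gas. Hyperuniformity holds for $s\leq d/2$, which adds the four-dimensional Coulomb gas and the planar gas with interaction $1/\abs{x}$. Theorem \ref{thm:trap} gives the surface law for the three-dimensional Coulomb gas in a quadratic trap, on average over the center of the ball. Theorem \ref{thm:dlr} constructs the potential and proves the DLR equations and non-rigidity for every limit of the periodic gas, in the whole range $0<s<d$.

To our knowledge these results are new, apart from the cases credited above and with one qualification. For a translation invariant law, bounds of order $R^s$ on smooth statistics can be summed over dyadic frequencies. This already suffices for the surface law in the planar Coulomb case. It loses a factor $\log R$ for the three-dimensional Coulomb gas, and it does not give hyperuniformity at $s=d/2$. We avoid the loss by bounding the potential itself. We do not settle hyperuniformity for $d/2<s<d$, or the surface law for a ball with a fixed center in the trap.

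\subsection{Strategy}
The potential $U$ of the particles is an RBF network whose coefficients all equal one. We analyze it by the method that Ward used to prove $L^p$ Bernstein inequalities on $\R^d$, \cite{r:ward}, following work on the sphere in \cite{r:mhaskar}. That method has two parts. Convolution with a dilated kernel gives a stability inequality, which bounds the coefficients by an $L^p$ norm of the network. The network is also split into a smooth part, which satisfies a Bernstein inequality, and a sum of localized kernels. In our notation the splitting is
\begin{equation*}
 U=K_R*U+\Phi_R*\nu,
\end{equation*}
where $\nu$ is the counting measure of the particles minus Lebesgue measure.

In \cite{r:ward} the RBF is continuous and $R$ is comparable to the separation radius. Our RBF is singular and our centers have no uniform separation, so in Section \ref{sec:stab} we prove both inequalities at every scale $R\geq1$. A weighted positivity lemma takes the place of diagonal dominance. In Section \ref{sec:inv} we deduce an inverse theorem: a network that is bounded below in space, and bounded above at its own centers, is bounded in a local $L^1$ norm. In Section \ref{sec:mom} we verify the two one-sided bounds for the gas by inserting or deleting a particle. The main theorems follow in Section \ref{sec:main}.

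Several other ingredients are borrowed. The insertion identity is due to Widom, \cite{r:widom}. Superpositions of Bessel potentials are used to truncate Riesz kernels in \cite{r:hess}. Induction from large scales to small ones is the usual route to local laws, cf.\ \cite{r:armstrong}, and the comparison with the nearest center comes from Ugaheri's maximum principle, cf.\ \cite[Chapter I]{r:landkof}. Mean value inequalities and maximum principles were applied to the Coulomb gas by Thoma, \cite{r:thoma1,r:thoma2}, and to its ground states by Lieb, cf.\ \cite{r:lewin}. The relation between stationary potentials and the spectral measure is developed for planar processes in \cite{r:sodin}.

\subsection{Notation and Formulas}
We fix $d\geq2$, $0\leq s<d$ and an inverse temperature $\beta>0$, and we set
\begin{equation*}
 \alpha=d-s,\qquad k=2d+1.
\end{equation*}
Constants $C$ may depend on $d$, $s$, $\beta$ and on parameters fixed in a statement. They never depend on $N$, on the scale $R$, or on the positions of the particles. The open ball with center $x$ and radius $R$ is $B(x,R)$, and $B_R=B(0,R)$. We write $\abs{D}$ for the volume of a set and $u_-=\max\{-u,0\}$.

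The Fourier transform is $\widehat f(\omega)=\int f(x)e^{-i\omega\cdot x}dx$. The standard decay of Bessel functions gives
\begin{equation}\label{eq:ball}
 |\widehat{1}_{B_R}(\omega)|^2\leq CR^{2d}(1+R\abs{\omega})^{-d-1}.
\end{equation}
The size of a function at scale $R$ will be measured by
\begin{equation*}
 \norm{u}_R=R^{-d}\int_{\R^d}\abs{u(x)}(1+\abs{x}/R)^{-d-\alpha}dx .
\end{equation*}
Note that $\norm{u}_R\leq t^d\norm{u}_{tR}$ for $t\geq1$.

\subsection{Riesz Gases}
Let $\Phi(x)=\abs{x}^{-s}$ if $s>0$, and $\Phi(x)=-\log\abs{x}$ if $s=0$. Its generalized Fourier transform is $\widehat\Phi(\omega)=c_{d,s}\abs{\omega}^{-\alpha}$ with $c_{d,s}>0$. The Coulomb case is $s=d-2$. For $N\geq2$, put $L=N^{1/d}$ and $\T=\R^d/L\mathbb{Z}^d$. The periodic interaction is the integrable function with Fourier series
\begin{equation*}
 G(x)=\frac1N\sum_{\omega\neq0}\widehat\Phi(\omega)e^{i\omega\cdot x},
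\end{equation*}
where sums over $\omega$ always run through $(2\pi/L)\mathbb{Z}^d$. It has mean zero, is bounded below, and is continuous off $L\mathbb{Z}^d$. The difference $G-\Phi$ has a finite limit $e_L$ at the origin. These standard facts can also be read off from Section \ref{sec:ker}. By scaling, $G(x)=L^{-s}G_1(x/L)$, where $G_1$ is the interaction of period one. Hence
\begin{equation}\label{eq:scale}
\begin{aligned}
 \abs{e_L}+\frac1N\int_\T\abs{G}&\leq CL^{-s} &&\text{if } s>0,\\
 G(x)-e_L&\geq-\log\abs{x}-C &&\text{if } s=0.
\end{aligned}
\end{equation}

Given distinct $x_1,\dots,x_N\in\T$, let $X\subset\R^d$ be the periodic set they define, and put
\begin{equation*}
 \mu=\sum_{x\in X}\delta_x,\qquad \nu=\mu-dx.
\end{equation*}
The measure $\nu$ has mean zero, and its other Fourier coefficients are $\nu_\omega=N^{-1}\sum_je^{-i\omega\cdot x_j}$. By a \emph{network} we mean a function
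\begin{equation*}
 U=\sum_{j=1}^NG(\cdot-x_j)+\text{constant}.
\end{equation*}
Its value at a center $x\in X$, with the singularity removed, is
\begin{equation*}
 U^*(x)=\lim_{y\to x}\bigl(U(y)-\Phi(y-x)\bigr).
\end{equation*}

The \emph{periodic Riesz gas} is the probability measure on $\T^N$ with density proportional to $e^{-\beta H_N}$, where $H_n=\sum_{i<j\leq n}G(x_i-x_j)$. Under this measure $\mu$ is a stationary point process of intensity one. We regard it as a random element of the space $\mathcal N$ of locally finite counting measures on $\R^d$, with the vague topology. A \emph{limit state} is a weak limit of its laws along a sequence $N\to\infty$.

\section{Stability}\label{sec:stab}
This section and the next are deterministic. We fix a network $U$, and our first aim is to bound both $\nu$ and the smooth part of $U$ in terms of $\norm{U}_R$.

\subsection{Convolution Kernels}\label{sec:ker}
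Let $\psi$ be the Sobolev spline with $\widehat\psi(\omega)=c_0(1+\abs{\omega}^2)^{-k}$. It is positive, radial and decreasing, and its derivatives of order at most $k$ are continuous and $O(e^{-\abs{x}/2})$. We choose $c_0>0$ so that
\begin{equation*}
 \int_0^\infty t^{\alpha}\widehat\psi(t\omega)\frac{dt}{t}=\widehat\Phi(\omega),
\end{equation*}
and we define the localized kernels
\begin{equation*}
 \Phi_R(x)=\int_0^Rt^{-s}\psi(x/t)\frac{dt}{t}=R^{-s}\Phi_1(x/R).
\end{equation*}
They are positive, radial, decreasing in $\abs{x}$ and increasing in $R$. We have $\int\Phi_R=aR^\alpha$ for a constant $a$, and $\Phi_1$ and $\nabla\Phi_1$ are $O(e^{-\abs{x}/3})$ for $\abs{x}\geq1$. The choice of $c_0$ means that $\Phi_R\uparrow\Phi$ if $s>0$, and that $\psi(0)=1$ if $s=0$. In both cases $\Phi-\Phi_R$ extends continuously to the origin.

Define $K$ by
\begin{equation*}
 \widehat K(\omega)=1-\frac{\widehat\Phi_1(\omega)}{\widehat\Phi(\omega)}
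 =\frac{c_0}{c_{d,s}}\int_{\abs{\omega}}^\infty\frac{r^{\alpha-1}}{(1+r^2)^k}dr,
\end{equation*}
and put $K_R=R^{-d}K(\cdot/R)$. Then $\widehat K>0$ and $\widehat K(0)=1$. The function $\widehat\Phi_1$ is smooth, and $\widehat K$ and its derivatives are $O(\abs{\omega}^{\alpha-2k})$ at infinity. Proposition \ref{pr:four}, applied to $\omega^\gamma\widehat K$, therefore gives
\begin{equation}\label{eq:K}
 \abs{\partial^\gamma K(x)}\leq C(1+\abs{x})^{-d-\alpha},\qquad\abs{\gamma}\leq k.
\end{equation}

Set $V_R=K_R*U$. A comparison of Fourier coefficients shows that
\begin{equation}\label{eq:split}
 U=V_R+\Phi_R*\nu=V_R+\Phi_R*\mu-aR^\alpha .
\end{equation}
We let the argument tend to a center and use $(\Phi-\Phi_R)(0)\leq(\Phi-\Phi_1)(0)$. For $R\geq1$ this yields
\begin{equation}\label{eq:center}
 V_R(x)+\sum_{x'\in X\setminus\{x\}}\Phi_R(x-x')\leq U^*(x)+CR^\alpha,\qquad x\in X.
\end{equation}

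\subsection{Bernstein and Stability Inequalities}
Since $1+\abs{y}/R\leq(1+\abs{x}/R)(1+\abs{x-y}/R)$, the bound \eqref{eq:K} implies the Bernstein inequality
\begin{equation}\label{eq:bern}
 \abs{\partial^\gamma V_R(x)}\leq CR^{-\abs{\gamma}}(1+\abs{x}/R)^{d+\alpha}\norm{U}_R,\qquad\abs{\gamma}\leq k.
\end{equation}
The stability inequality concerns smooth sums of the coefficients, and for this reason it needs no separation.

\begin{proposition}\label{pr:stab}
Fix $\varepsilon>0$. If $f\in C^k(\R^d)$ and $\abs{\partial^\gamma f(x)}\leq R^{-\abs{\gamma}}e^{-\varepsilon\abs{x}/R}$ for $\abs{\gamma}\leq k$, then
\begin{equation*}
 \abs{\int f\,d\nu}\leq CR^s\norm{U}_R .
\end{equation*}
\end{proposition}
\begin{proof}
Define $h$ by $\widehat h=c_{d,s}^{-1}\abs{\cdot}^\alpha\widehat f$. If $R=1$, the derivatives of $\widehat f$ of order at most $k$ are $O((1+\abs{\omega})^{-k})$, so Proposition \ref{pr:four} applies to $\widehat h$. After scaling we get
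\begin{equation*}
 \abs{h(x)}\leq CR^{-\alpha}(1+\abs{x}/R)^{-d-\alpha}
\end{equation*}
for every $R$. The periodizations of $f$ and $h$ have absolutely convergent Fourier series, and $\widehat h(0)=0$. Therefore
\begin{equation*}
 \int f\,d\nu=\sum_{\omega\neq0}\nu_\omega\widehat f(-\omega)=\int hU\,dx,
\end{equation*}
and the result follows from $d-\alpha=s$.
\end{proof}

\subsection{Weighted Positivity}
The kernel $\Phi_R-\Phi_1$ is positive definite. We will need this property to survive multiplication by the weight
\begin{equation*}
 \eta_R(x)=\exp\bigl(-\delta\sqrt{1+\abs{x}^2/R^2}\bigr).
\end{equation*}

\begin{lemma}\label{lem:pos}
There is a $\delta\in(0,1/4]$, depending only on $d$, such that
\begin{equation*}
 \int\eta_R(V_1-V_R)\,d\nu\geq0\qquad\text{for all }R\geq1.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{eq:split},
\begin{equation*}
 V_1-V_R=\int_1^Rt^{-s}\,\psi(\cdot/t)*\nu\,\frac{dt}{t},
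\end{equation*}
so it is enough to treat a single $t\leq R$. Let $\tau$ be the image of $\nu$ under $x\mapsto x/t$, and put $u=\psi*\tau$ and $\eta=\eta_R(t\,\cdot)$. We must show that $\int\eta u\,d\tau\geq0$.

As $\tau$ is periodic, $u$ has bounded continuous derivatives up to order $k$. Also $(1-\Delta)^ku=c_0\tau$, and $\abs{\partial^\gamma\eta}\leq C\delta\eta$ for $1\leq\abs{\gamma}\leq k$. Write $(1+\abs{\omega}^2)^k=\sum_{\abs{\gamma}\leq k}b_\gamma\omega^{2\gamma}$, where every $b_\gamma\geq1$. The exponential decay of $\eta$ allows us to integrate by parts. The Leibniz rule and the Cauchy--Schwarz inequality then give
\begin{align*}
 c_0\int\eta u\,d\tau&=\sum_{\abs{\gamma}\leq k}b_\gamma\int\partial^\gamma(\eta u)\,\partial^\gamma u\,dx\\
 &\geq(1-C\delta)\sum_{\abs{\gamma}\leq k}b_\gamma\int\eta\abs{\partial^\gamma u}^2dx,
\end{align*}
with $C$ depending only on $d$. This is nonnegative for small $\delta$.
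\end{proof}

We fix this $\delta$. Proposition \ref{pr:stab} with $\varepsilon=\delta/2$ applies to a multiple of $\eta_R^{1/2}$, and by \eqref{eq:bern} to a multiple of $\eta_RV_R$. We obtain
\begin{equation}\label{eq:two}
 \int\eta_R^{1/2}d\mu\leq C\bigl(R^d+R^s\norm{U}_R\bigr),\qquad
 \abs{\int\eta_RV_R\,d\nu}\leq CR^s\norm{U}_R^2 .
\end{equation}

\section{An Inverse Theorem}\label{sec:inv}
We now recover the size of a network from one-sided information. Throughout this section we assume that, for some $A\geq1$ and $b\geq1$,
\begin{align}
 \int_{B(y,1)}U_-\,dx&\leq b\bigl(A+\log(1+\abs{y})\bigr),\qquad y\in\R^d,\label{eq:H1}\\
 U^*(x)&\leq b\bigl(A+\log(1+\abs{x})\bigr),\qquad x\in X.\label{eq:H2}
\end{align}
Constants may depend on $b$, but not on $A$. For $R\geq1$ we write
\begin{equation*}
 \ell(R)=A+\log R,\qquad m(R)=R^{-d}\int_{B_R}\abs{U}dx.
\end{equation*}

\subsection{Large Scales}
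The first step is an inequality whose nonlinear terms carry the small factor $R^{-\alpha}$.

\begin{lemma}\label{lem:step}
For every $R\geq1$,
\begin{equation*}
 m(R)\leq C\ell(R)+CR^{-\alpha}\bigl(\ell(R)\norm{U}_R+\norm{U}_R^2\bigr).
\end{equation*}
For $R\geq L$ we have $m(R)\leq C\ell(R)$.
\end{lemma}
\begin{proof}
Write $\eta=\eta_R$. Since $\eta(x+y)\leq e^{\abs{y}/4}\eta(x)$, we have $\Phi_1*\eta\leq C\eta$. We use \eqref{eq:split} at scale one, then $dx=d\mu-d\nu$, and then Lemma \ref{lem:pos}:
\begin{align*}
 \int\eta U\,dx&\leq\int\eta V_1\,dx+C\int\eta\,d\mu\\
 &\leq\int\eta(V_1+C)\,d\mu-\int\eta V_R\,d\nu .
\end{align*}
By \eqref{eq:center}, $V_1\leq U^*+C$ on $X$. Hence \eqref{eq:H2} gives $\eta(V_1+C)\leq C\ell(R)\eta^{1/2}$ on $X$. By \eqref{eq:H1}, $\int\eta U_-\,dx\leq CR^d\ell(R)$. The first claim now follows from \eqref{eq:two} and $\abs{U}=U+2U_-$.

For the second claim, note that $U$ and $V_1$ have the same mean and that
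\begin{equation*}
 \frac1N\int_\T V_1\,d\nu=\sum_{\omega\neq0}\widehat K(\omega)\widehat\Phi(\omega)\abs{\nu_\omega}^2\geq0.
\end{equation*}
Taking $[0,L)^d$ as the period cell, we get
\begin{equation*}
 \int_\T U\,dx\leq\int_\T V_1\,d\mu\leq CN\ell(L).
\end{equation*}
Together with \eqref{eq:H1} this gives $\int_\T\abs{U}dx\leq CN\ell(L)$, and periodicity finishes the proof.
\end{proof}

\begin{proposition}\label{pr:large}
If $R\geq A^{1/\alpha}$, then $\norm{U}_R\leq C\ell(R)$.
\end{proposition}
\begin{proof}
Let $M(R)=\sup_{j\geq0}m(2^jR)/\ell(2^jR)$. Splitting $\R^d$ into dyadic annuli gives
\begin{equation}\label{eq:annuli}
 \norm{U}_R\leq C\sum_{j\geq0}2^{-j\alpha}m(2^jR)\leq C\ell(R)M(R).
\end{equation}
By Lemma \ref{lem:step}, there is a constant $C_1$ such that $M(R)\leq C_1$ for $R\geq L$, and
\begin{equation}\label{eq:boot}
 \frac{m(R)}{\ell(R)}\leq C_1+C_1R^{-\alpha}\ell(R)\bigl(M(R)+M(R)^2\bigr)\qquad\text{for }R\geq1.
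\end{equation}
Moreover $M(R)\leq2^{d+1}M(2R)$, because $m(R)\leq2^dm(2R)$ and $\ell(2R)\leq2\ell(R)$.

Put $C_2=2^{d+2}C_1$. We can choose $C_3\geq1$, independently of $A$, so that
\begin{equation*}
 R^{-\alpha}\ell(R)(C_2+C_2^2)\leq1\qquad\text{for }R\geq C_3A^{1/\alpha}.
\end{equation*}
Suppose that $R$ is in this range and $M(2R)\leq2C_1$. Then $M(R)\leq C_2$, so \eqref{eq:boot} gives $m(R)/\ell(R)\leq2C_1$, and therefore $M(R)\leq2C_1$. Descending from a scale $2^jR\geq L$, we conclude that $M(R)\leq2C_1$ for all $R\geq C_3A^{1/\alpha}$. The proposition follows from \eqref{eq:annuli} and $\norm{U}_R\leq C_3^d\norm{U}_{C_3R}$.
\end{proof}

\subsection{Small Scales}
Below the scale $A^{1/\alpha}$, the positivity of the coefficients lets us compare the network at any point with its value at the nearest center.

\begin{theorem}\label{thm:inv}
If a network $U$ satisfies \eqref{eq:H1} and \eqref{eq:H2}, then
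\begin{equation*}
 \norm{U}_r\leq C(A+\log r)\qquad\text{for all }r\geq1.
\end{equation*}
\end{theorem}
\begin{proof}
Put $R=A^{1/\alpha}$, so that $\ell(R)\leq CA$. Only $r\leq R$ remains to be treated. If $t\geq1$ and $X$ misses $B_{tR}$, we apply Propositions \ref{pr:stab} and \ref{pr:large} to a bump function supported in that ball. This gives $(tR)^d\leq C(tR)^sA(1+\log t)$, and so $t\leq C$. Thus $X$ meets $B_{CR}$.

Let $\abs{y}\leq2R$, and let $x$ be a center nearest to $y$. Then $\abs{x}\leq CR$, and $\abs{x-x'}\leq2\abs{y-x'}$ for every $x'\in X$. Consequently
\begin{equation*}
 \sum_{x'\neq x}\Phi_R(y-x')\leq2^s\sum_{x'\neq x}\Phi_{2R}(x-x')
 \leq2^s\bigl(U^*(x)+CR^\alpha-V_{2R}(x)\bigr)\leq CA,
\end{equation*}
where we used \eqref{eq:center}, \eqref{eq:H2}, \eqref{eq:bern} and Proposition \ref{pr:large}. Since $\Phi_R\geq\Phi_1$, this shows that $\mu(B(y,2))\leq CA$. We also have $\abs{V_R(y)}\leq CA$ and $\Phi_R-\Phi_1\leq\psi(0)\log R\leq CA$. Hence \eqref{eq:split} gives
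\begin{equation*}
 \abs{U(y)}\leq\Phi_1(y-x)+CA.
\end{equation*}
The function $\Phi_1$ is integrable, and it is bounded outside $B_1$. It follows that
\begin{equation*}
 \int_{B(y,1)}\abs{U}\leq CA+C\mu(B(y,2))\leq CA\qquad\text{for }\abs{y}\leq R.
\end{equation*}
So $B_R$ contributes at most $CA$ to $\norm{U}_r$. Outside $B_R$, the weight in $\norm{\cdot}_r$ is at most $R^\alpha\abs{y}^{-d-\alpha}$, and this region contributes at most $C\norm{U}_R\leq CA$.
\end{proof}

\section{Moments of the Potential}\label{sec:mom}
We return to the gas, and from now on $U=\sum_jG(\cdot-x_j)$ has mean zero. Our task is to verify \eqref{eq:H1} and \eqref{eq:H2} with a random $A$ that has an exponential moment.

Let $p(x)=(1+\abs{x})^{-d-1-\beta}$. For a function $W$ with values $W^*$ at the centers, define
\begin{equation}\label{eq:Y}
 Y(W)=\int_{\R^d}p\,e^{-\beta W}dx+\sum_{x\in X}p(x)e^{\beta W^*(x)}.
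\end{equation}
Then $W$ satisfies \eqref{eq:H1} and \eqref{eq:H2} with $A=\log(e+Y(W))$ and with $b$ depending only on $d$ and $\beta$. Indeed, $e^{\beta W^*(x)}\leq Y(W)/p(x)$, and Jensen's inequality gives
\begin{equation*}
 \exp\Bigl(\frac{\beta}{\abs{B_1}}\int_{B(y,1)}W_-\Bigr)\leq1+\frac{CY(W)}{p(y)}.
\end{equation*}

\begin{proposition}\label{pr:Y}
There is a real random variable $c$, equal to zero if $s>0$, such that $\E\,Y(U-c)\leq C$.
\end{proposition}
\begin{proof}
Write $U^i=U-G(\cdot-x_i)$. If $x\in X$ represents $x_i$, then $U^*(x)=U^i(x_i)+e_L$. Given the other particles, $x_i$ has density proportional to $e^{-\beta U^i}$.

Suppose first that $s>0$. Keeping the torus fixed, let $\E_n$ denote expectation for the gas of $n\leq N+1$ particles, and let $Z_n=N^{-n}\int_{\T^n}e^{-\beta H_n}$. The function $G-K*G+a/N$ is the periodization of $\Phi_1$, so it is nonnegative. The function $K*G$ is positive definite, and since $\alpha<d$,
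\begin{equation*}
 K*G(0)\leq\frac CN\sum_{\omega\neq0}\abs{\omega}^{-\alpha}(1+\abs{\omega})^{\alpha-2k}\leq C.
\end{equation*}
This gives the classical bound $2H_n\geq-an^2/N-Cn\geq-Cn$.

By translation invariance and Jensen's inequality, for every $y$,
\begin{align*}
 \frac{Z_n}{Z_{n-1}}&=\E_{n-1}e^{-\beta U(y)}\geq1,\\
 \frac{Z_{n-1}}{Z_n}&=\E_ne^{\beta U^1(x_1)}\geq\exp\Bigl(\frac{2\beta}{n}\E_nH_n\Bigr)\geq e^{-C\beta}.
\end{align*}
Taking $n=N+1$, we get $\E e^{-\beta U(y)}\leq C$. Taking $n=N$ and using \eqref{eq:scale}, we get
\begin{equation*}
 \E\sum_{x\in X}p(x)e^{\beta U^*(x)}=e^{\beta e_L}\frac{Z_{N-1}}{Z_N}\int p\,dx\leq C.
\end{equation*}
Hence $\E\,Y(U)\leq C$.

Now let $s=0$, and let $w$ be the periodization of $(1+\abs{x})^{-d-1}$. Conditioning on the particles other than $x_i$, we find
\begin{equation*}
 \E\int_\T w(x_i)w(y)e^{\beta(U^i(x_i)-U^i(y))}dy=\Bigl(\int_\T w\Bigr)\E\,w(x_i)=\frac CN.
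\end{equation*}
If $x$ represents $x_i$, then \eqref{eq:scale} shows that
\begin{equation*}
 U^i(x_i)-U^i(y)\geq U^*(x)-U(y)-\log(1+\abs{x})-\log(1+\abs{y})-C.
\end{equation*}
We unfold the periodizations and sum over $i$ to obtain
\begin{equation*}
 \E\Bigl[\sum_{x\in X}p(x)e^{\beta U^*(x)}\int p\,e^{-\beta U}dy\Bigr]\leq C.
\end{equation*}
It remains to define $c$ by $e^{-\beta c}=\int p\,e^{-\beta U}dy$.
\end{proof}

Combining this with the inverse theorem gives a local law at all scales, for the whole range of $s$.

\begin{theorem}\label{thm:mom}
Fix $f\in C_c^\infty(\R^d)$. If $s>0$, there are $\varepsilon,C>0$ such that, for all $N$ and all $R\geq1$,
\begin{equation*}
 \E\exp\bigl(\varepsilon\norm{U}_R\bigr)\leq C,\qquad
 \E\exp\Bigl(\varepsilon R^{-s}\abs{\int f(x/R)\,d\nu(x)}\Bigr)\leq C.
\end{equation*}
If $s=0$, the second bound holds with $1/\log(eR)$ in place of $R^{-s}$.
\end{theorem}
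\begin{proof}
Let $A=\log(e+Y(U-c))$. Then $\E e^A\leq C$, and Theorem \ref{thm:inv} gives $\norm{U-c}_R\leq C(A+\log R)$. For $s=0$ we conclude with Proposition \ref{pr:stab}.

For $s>0$ we have $c=0$, so $J(y)=\int_{B(y,1)}\abs{U}$ satisfies $J(0)\leq CA$. All the variables $J(y)$ have the same law, and $\norm{U}_R$ is at most a constant times a weighted average of them. Jensen's inequality gives the first bound, and Proposition \ref{pr:stab} gives the second.
\end{proof}

In particular, $\mu(B_1)$ has an exponential moment that is bounded in $N$. Hence limit states exist, and each is stationary with intensity one.

\section{Charge Fluctuations and Gibbs Equations}\label{sec:main}
The bounds on the potential now lead to the main theorems. We treat the periodic gas first, then the trapped gas, and finally the infinite system.

\subsection{The Surface Law}

\begin{theorem}\label{thm:var}
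Let $d\geq2$, $0\leq s<d$ and $\beta>0$. For the periodic Riesz gas with any $N$, and for every limit state,
\begin{equation*}
 \Var\mu(B_R)\leq CR^{\max\{d-1,\,2s\}},\qquad R\geq1.
\end{equation*}
If $2s>d-1$, every limit state satisfies $\Var\mu(B_R)=o(R^{2s})$ as $R\to\infty$. In particular, every limit state is hyperuniform when $s\leq d/2$.
\end{theorem}
\begin{proof}
Define the spectral measure $\sigma_N=\sum_{\omega\neq0}\E\abs{\nu_\omega}^2\delta_\omega$. If $f$ is bounded and has compact support, stationarity and Parseval's identity on $\T$ give
\begin{equation}\label{eq:spec}
 \E\abs{f*\nu(0)}^2=\int|\widehat f|^2d\sigma_N .
\end{equation}
For $f(x)=e^{i\xi\cdot x}1_{B_1}(x)$, the function $|\widehat f|$ is bounded below on $B(\xi,1)$, and the left side is bounded by Theorem \ref{thm:mom}. Hence
\begin{equation}\label{eq:high}
 \sigma_N(B(\xi,1))\leq C\qquad\text{for all }\xi\in\R^d.
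\end{equation}

Put $q=\min\{2\alpha,d+1\}$. We claim that
\begin{equation}\label{eq:low}
 \int_{B_1}\abs{\omega}^{-q}d\sigma_N\leq C.
\end{equation}
If $s>0$, Parseval's identity, \eqref{eq:bern} and Theorem \ref{thm:mom} give
\begin{equation*}
 \int\widehat K^2\,\widehat\Phi^2\,d\sigma_N=\E\,V_1(0)^2\leq C\,\E\norm{U}_1^2\leq C.
\end{equation*}
This proves the claim, since $\widehat K$ is bounded below on $B_1$. If $s=0$, we apply \eqref{eq:spec} and Theorem \ref{thm:mom} to the dilates of a nonnegative bump function supported in $B_1$. This gives $\sigma_N(B_{1/R})\leq CR^{-2d}\log^2(eR)$. As $q=d+1<2d$, summation over dyadic $R$ proves the claim.

By \eqref{eq:ball}, \eqref{eq:high} and \eqref{eq:low},
\begin{align*}
 \Var\mu(B_R)&\leq CR^{2d-q}\int_{B_1}\abs{\omega}^{-q}d\sigma_N+CR^{d-1}\int_{\abs{\omega}\geq1}\abs{\omega}^{-d-1}d\sigma_N\\
 &\leq CR^{2d-q},
\end{align*}
which is \eqref{eq:main}.

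Given a limit state, pass to a subsequence along which $\sigma_N$ converges vaguely to a measure $\sigma$. By lower semicontinuity, $\sigma$ satisfies \eqref{eq:high} and \eqref{eq:low}, and it has no atom at the origin. Fatou's lemma, together with the uniform control of tails from \eqref{eq:ball} and \eqref{eq:high}, shows that the limit state has $\Var\mu(B_R)\leq\int|\widehat1_{B_R}|^2d\sigma$. So \eqref{eq:main} holds for it as well. If $2s>d-1$, then $q=2\alpha<d+1$ and
\begin{equation*}
 R^{-2s}\Var\mu(B_R)\leq C\int_{B_1}\frac{\abs{\omega}^{-q}\,d\sigma}{(1+R\abs{\omega})^{d+1-q}}+CR^{d-1-2s}.
\end{equation*}
The right side tends to zero by dominated convergence.
\end{proof}

\subsection{The Trapped Gas}
In this subsection $d=3$ and $s=1$, and there is no periodicity. The particles have density proportional to
\begin{equation}\label{eq:trap}
 \exp\Bigl(-\beta\sum_{i<j}\frac{1}{\abs{x_i-x_j}}-\frac{2\pi\beta}{3}\sum_i\abs{x_i}^2\Bigr)
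\end{equation}
on $(\R^3)^N$. We put $X=\{x_1,\dots,x_N\}$, $\mu=\sum_i\delta_{x_i}$ and $\nu=\mu-dx$. The equilibrium density is one on the ball $B_\rho$ of volume $N$. Here the maximum principle can replace the induction of Section \ref{sec:inv}.

\begin{theorem}\label{thm:trap}
Fix $\beta>0$ and $0<\theta<1$. For the gas \eqref{eq:trap}, all $N$ and all $R\geq1$,
\begin{equation*}
 \frac1N\int_{\abs{z}+R<\theta\rho}\E\bigl(\mu(B(z,R))-\abs{B_R}\bigr)^2dz\leq CR^2 .
\end{equation*}
\end{theorem}
\begin{proof}
Let $r=(1-\theta)\rho/2$. We may assume $r\geq1$, since the claim is trivial for bounded $N$. Define
\begin{equation*}
 W(y)=\Phi*\mu(y)+\frac{2\pi}{3}\abs{y}^2-c,
\end{equation*}
where the random constant $c$ is chosen so that $\int e^{-\beta W}=N$. Then $-\Delta W=4\pi\nu$.

Put $W^i=W-\Phi(\cdot-x_i)\leq W$, so that $W^*(x_i)=W^i(x_i)$. The conditional density of $x_i$ given the other particles is $g_i=e^{-\beta W^i}/\int e^{-\beta W^i}$, in which $c$ cancels. Since $e^{\beta W^*(x_i)}\leq1/(Ng_i(x_i))$, we have
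\begin{equation*}
 \E\sum_if(x_i)e^{\beta W^*(x_i)}\leq\int f\,dx\qquad\text{for }f\geq0.
\end{equation*}
Define $Y_z$ as in \eqref{eq:Y} with $p(\cdot-z)$ in place of $p$, and let $A_z=\log(e+Y_z)$. Then
\begin{equation}\label{eq:Az}
 \int_{B_\rho}\E A_z^2\,dz\leq C\int_{B_\rho}\E(e+Y_z)\,dz\leq CN,
\end{equation}
and $W$ satisfies \eqref{eq:H1} and \eqref{eq:H2} with $A=A_z$ and the origin moved to $z$. The function $W^i-\frac{2\pi}3\abs{\cdot-x_i}^2$ is superharmonic, so the mean of $W$ over $B(x_i,2)$ is at most $W^*(x_i)+C$. Therefore
\begin{equation}\label{eq:near}
 \int_{B(x_i,2)}\abs{W}\leq C\bigl(A_z+\log(1+\abs{x_i-z})\bigr).
\end{equation}

Fix $z$ with $\abs{z}\leq\theta\rho+1$, so that $B(z,r)\subset B_\rho$. Let $D=B_\rho\setminus B(z,r)$ and
\begin{equation*}
 \varphi(y)=\Phi*1_D(y)+\frac{2\pi}{3}\abs{y}^2.
\end{equation*}
By Newton's theorem, $\Phi*1_{B_\rho}(y)+\frac{2\pi}3\abs{y}^2-2\pi\rho^2$ vanishes on $B_\rho$, is nonnegative, and is at least $\frac\pi6\abs{y}^2$ for $\abs{y}\geq2\rho$. Likewise,
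\begin{equation*}
 \Phi*1_{B(z,r)}(z)-\Phi*1_{B(z,r)}(y)\geq\frac{2\pi}{3}\min\{\abs{y-z},r\}^2,
\end{equation*}
with equality on $B(z,r)$. Hence $\varphi(y)-\varphi(z)\geq\varepsilon\abs{y-z}^2$ for all $y$, where $\varepsilon>0$ depends only on $\theta$, and $\varphi\leq\varphi(z)+C$ on $B(z,1)$.

Let a bar denote averaging over unit balls. The function $\overline W-\overline\varphi+c$ is the Newtonian potential of $\overline{\mu-1_D}$. It is continuous and tends to zero at infinity. It is positive far away, because the total charge is $\abs{B_r}>0$. It is also subharmonic outside the closed unit balls about the particles. Its maximum is therefore attained at a point $y$ with $\abs{y-x_i}\leq1$ for some $i$. By \eqref{eq:near},
\begin{align*}
 \overline W(z)&\leq\overline W(y)-\overline\varphi(y)+\overline\varphi(z)\\
 &\leq C\bigl(A_z+\log(2+\abs{y-z})\bigr)-\varepsilon\abs{y-z}^2\leq CA_z.
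\end{align*}
Together with \eqref{eq:H1}, this gives $\int_{B(z,1)}\abs{W}\leq CA_z$.

Testing $-\Delta W=4\pi\nu$ against a cutoff function now yields $\mu(B(z,1/2))\leq CA_z$. Subtract from $W$ the potentials of the particles in $B(z,1/2)$ and the function $\frac{2\pi}3\abs{\cdot-z}^2$. What remains is harmonic on that ball, with $L^1$ norm at most $CA_z$. Since $\Phi$ is locally square integrable, $\norm{W}_{L^2(B(z,1/4))}\leq CA_z$. We square, integrate in $z$ and use \eqref{eq:Az} to get
\begin{equation*}
 \E\norm{W_0}_{L^2}^2\leq CN,\qquad\text{where }W_0=W1_{B_{\theta\rho}}.
\end{equation*}

On the open set $\abs{z}+R<\theta\rho$, we have $4\pi\,1_{B_R}*\nu=-\Delta(1_{B_R}*W_0)$ in the sense of distributions. By \eqref{eq:ball}, $\abs{\omega}^2|\widehat1_{B_R}(\omega)|\leq CR$. Plancherel's theorem therefore gives $\norm{\Delta(1_{B_R}*W_0)}_{L^2}\leq CR\norm{W_0}_{L^2}$, which completes the proof.
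\end{proof}

\subsection{The Infinite Gas}
We return to the periodic gas and assume $s>0$. For $\mu\in\mathcal N$, define its potential against the uniform background by
\begin{equation}\label{eq:Psi}
 \Psi(x,\mu)=\limsup_{R\to\infty,\ R\in\mathbb{N}}\bigl(\Phi_R*\mu(x)-aR^\alpha\bigr).
\end{equation}
Since $\Phi_R\uparrow\Phi$, we have
\begin{equation}\label{eq:add}
 \Psi(x,\mu+\delta_y)=\Psi(x,\mu)+\Phi(x-y),\qquad y\neq x.
\end{equation}
We write $\mu_{D^c}$ for the restriction of $\mu$ to the complement of $D$. A measurable function on $\mathcal N$ is a \emph{tail function} if, for every bounded $D$, it depends only on $\mu_{D^c}$.

Two standard facts will be used. The first is Wiener's ergodic theorem: the averages of a stationary integrable random field over $B(x,r)$ converge almost surely, as $r\to\infty$, to a translation invariant random variable that does not depend on $x$. The second is that, under a stationary law on $\mathcal N$, a translation invariant random variable agrees almost surely with a tail function. This is \cite[Proposition 14.9]{r:georgii}, applied to the restrictions of $\mu$ to unit cubes.

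\begin{theorem}\label{thm:dlr}
Let $d\geq2$, $0<s<d$ and $\beta>0$, and let $P$ be a limit state.
\begin{enumerate}
 \item[(i)] Almost surely, \eqref{eq:Psi} is a finite limit for almost every $x$.
 \item[(ii)] There is a tail function $z:\mathcal N\to(0,\infty)$ with the following property. For every bounded Borel set $D$, the conditional law of the particles in $D$, given $\mu_{D^c}$, is proportional to
 \begin{equation*}
 \frac{z^n}{n!}\exp\Bigl(-\beta\sum_{i<j}\Phi(y_i-y_j)-\beta\sum_i\Psi(y_i,\mu_{D^c})\Bigr)dy_1\cdots dy_n
 \end{equation*}
 on $\bigcup_{n\geq0}D^n$.
 \item[(iii)] If $\abs{D}>0$, then almost surely every $n\geq0$ has positive conditional probability of being the value of $\mu(D)$. In particular, $P$ is not number rigid.
\end{enumerate}
\end{theorem}
\begin{proof}
We first pass to the limit in the potential. Let $\Phi^0$ be $\Phi$ times a smooth nonnegative cutoff that has compact support and equals one near the origin. For the periodic gas, put
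\begin{equation*}
 T=U-\Phi^0*\mu=V_1-a+(\Phi_1-\Phi^0)*\mu,\qquad
 \zeta=\Bigl(\frac1N\int_\T e^{-\beta U^1}\Bigr)^{-1}.
\end{equation*}
Jensen's inequality gives $0<\zeta\leq1$, and $\zeta$ is unchanged when all particles are translated together. The kernel $\Phi_1-\Phi^0$ is $C^1$, and both it and its gradient are $O(e^{-\abs{x}/3})$. Hence \eqref{eq:bern} and \eqref{eq:two} give $\norm{T}_{C^1(B_r)}\leq C_r(1+\norm{U}_1)$ for each $r$.

By Theorem \ref{thm:mom}, the laws of $(\mu,T,\zeta)$ are tight in $\mathcal N\times C(\R^d)\times[0,1]$. We pass to a subsequence of the sequence defining $P$, and by Skorokhod's theorem we may assume that the triples converge almost surely. We use the same letters for the limit and set $U=T+\Phi^0*\mu$. The limit law is invariant under translating $\mu$ and $T$ while keeping $\zeta$ fixed.

The potentials converge almost surely in $L^1_{\rm loc}$. The second moments of $\mu(B(y,1))$ and $\int_{B(y,1)}\abs{U}$ are bounded uniformly in $y$ and $N$. It follows that $\int f\,d\mu$ and $\int fU\,dx$ converge in mean whenever $f$ is continuous and $O((1+\abs{x})^{-d-\alpha})$. Testing \eqref{eq:split} against smooth compactly supported functions, we see that the limit satisfies
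\begin{equation*}
 U=K_R*U+\Phi_R*\mu-aR^\alpha
\end{equation*}
almost everywhere, for all $R\in\mathbb{N}$.

By Wiener's theorem, the averages of $U$ over large balls converge to an invariant random variable $\kappa$, and those of $\abs{U}$ stay bounded. The kernel $K$ is radial and continuous, and it has integral one. By \eqref{eq:K}, it can be approximated by linear combinations of indicators of centered balls, with error at most $\varepsilon(1+\abs{x})^{-d-\alpha/2}$ for any $\varepsilon>0$. So $K_R*U(x)\to\kappa$ almost surely for each $x$. This proves (i), with
\begin{equation}\label{eq:ident}
 \Psi(x,\mu)=U(x)-\kappa\qquad\text{for almost every }x.
\end{equation}

Next we pass to the limit in the conditional law of one particle. Let $B$ be a ball. Let $f(x,\mu)\geq0$ be bounded and continuous, vanish for $x\notin B$, and depend on $\mu$ only through its restriction to $B$. For $M>0$ and $u\in(-\infty,\infty]$, put $\chi(u)=\min\{1,\max\{0,u+M\}\}$. For large $N$, conditioning on $x_2,\dots,x_N$ gives
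\begin{multline*}
 \E\int f(x,\mu-\delta_x)\,\chi(U^*(x)-e_L)\,d\mu(x)\\
 =\int\E\bigl[f(x,\mu^1)\,\zeta\,\chi(U^1(x))e^{-\beta U^1(x)}\bigr]dx,
\end{multline*}
where $\mu^1$ is $\mu$ without the copies of $x_1$. The particle $x_1$ is uniform on $\T$, and $\chi(u)e^{-\beta u}$ is bounded and Lipschitz. By \eqref{eq:scale}, replacing $(\mu^1,U^1)$ with $(\mu,U)$ changes the right side by $O(N^{-1}+L^{-s})$. After this replacement the right side converges by bounded convergence.

On the left side we have
\begin{equation*}
 U^*(x)=T(x)+\Phi^0*(\mu-\delta_x)(x),
\end{equation*}
which is a continuous function of $(x,\mu-\delta_x,T)$ with values in $(-\infty,\infty]$. Also $e_L\to0$, and $\mu(B)$ is uniformly integrable. So the left side converges as well. Letting $N\to\infty$ and then $M\to\infty$, and using \eqref{eq:ident}, we obtain
\begin{equation}\label{eq:gnz}
 \E\int f(x,\mu-\delta_x)\,d\mu(x)=\int\E\bigl[f(x,\mu)\,z(\mu)e^{-\beta\Psi(x,\mu)}\bigr]dx,
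\end{equation}
where $z(\mu)=\E[\zeta e^{-\beta\kappa}\mid\mu]$. By the monotone class theorem, \eqref{eq:gnz} holds for all measurable $f\geq0$.

The variable $z$ is translation invariant, so we may take it to be a tail function. Choosing $f=1_B(x)$ shows that $z<\infty$ almost surely. Choosing $f=1_{\{z=0\}}$ shows that $\mu=0$ almost surely on $\{z=0\}$. But $P(\mu=0)=0$ by Theorem \ref{thm:var} and Chebyshev's inequality. After a change on a null tail event, we therefore have $0<z<\infty$ everywhere. Choosing $f=1_{\{\mu(\{x\})>0\}}$ shows that there are no multiple points.

The rest is the argument of Nguyen and Zessin, \cite{r:nguyen}. Let
\begin{equation*}
 \lambda_n(y,\mu)=\frac{z(\mu)^n}{n!}\exp\Bigl(-\beta\sum_{i<j}\Phi(y_i-y_j)-\beta\sum_i\Psi(y_i,\mu)\Bigr).
\end{equation*}
On the event $\mu(D)=n$, we remove the $n$ particles of $D$ one at a time by \eqref{eq:gnz}, using \eqref{eq:add} and the tail property of $z$. Summing over $n$ gives, for measurable $F\geq0$,
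\begin{equation}\label{eq:dlr}
 \E F(\mu)=\E\Bigl[1_{\{\mu(D)=0\}}\sum_{n\geq0}\int_{D^n}F\Bigl(\mu+\sum_i\delta_{y_i}\Bigr)\lambda_n(y,\mu)\,dy\Bigr].
\end{equation}
Let $\Xi(\mu)=\sum_n\int_{D^n}\lambda_n(y,\mu)\,dy\geq1$. Taking $F$ to depend only on $\mu_{D^c}$, we see that the law of $\mu_{D^c}$ has density $1_{\{\mu(D)=0\}}\Xi$ with respect to $P$. Thus, almost surely, $\Xi(\mu_{D^c})$ is finite and, by (i), $\Psi(\cdot,\mu_{D^c})$ is finite almost everywhere. Formula \eqref{eq:dlr} now says that the conditional density is $\lambda_n(y,\mu_{D^c})/\Xi(\mu_{D^c})$, which is (ii). This density is positive almost everywhere on each $D^n$, which is (iii).
\end{proof}

\appendix
\section{Fourier Integrals}
The following estimate was used for the kernel $K$ and in the stability inequality. Recall that $0<\alpha\leq d$ and $k=2d+1>d+\alpha$.

\begin{proposition}\label{pr:four}
Let $F$ be $C^k$ on $\R^d\setminus\{0\}$, and let $M>0$. Suppose that $F=F_0+\abs{\cdot}^\alpha F_1$ on $B_2$, where $F_0$ and $F_1$ have norm at most $M$ in $C^k(B_2)$. Suppose also that $\abs{\partial^\gamma F(\omega)}\leq M\abs{\omega}^{-d-1}$ for $\abs{\omega}\geq1$ and $\abs{\gamma}\leq k$. Then the inverse Fourier transform of $F$ satisfies
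\begin{equation*}
 \abs{F^\vee(x)}\leq CM(1+\abs{x})^{-d-\alpha}.
\end{equation*}
\end{proposition}
\begin{proof}
Take $\chi\in C_c^\infty(B_2)$ equal to one on $B_1$. The derivatives of $(1-\chi)F+\chi F_0$ of order at most $k$ have $L^1$ norm at most $CM$. The inverse transform of this function is therefore bounded by $CM(1+\abs{x})^{-k}$.

What remains of $F$ is the sum over $j\geq0$ of
\begin{equation*}
 \bigl(\chi(2^j\omega)-\chi(2^{j+1}\omega)\bigr)\abs{\omega}^\alpha F_1(\omega).
\end{equation*}
After the substitution $\omega=2^{-j}\xi$, each term is supported in a fixed annulus and has $C^k$ norm at most $CM2^{-j\alpha}$. Integration by parts bounds its inverse transform by
\begin{equation*}
 CM2^{-j(d+\alpha)}(1+2^{-j}\abs{x})^{-k}.
\end{equation*}
Since $k>d+\alpha$, summing separately over $2^j\leq\abs{x}$ and $2^j>\abs{x}$ gives the result.
\end{proof}

\end{document}
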